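# Heavy-tailed priors beyond white noise: optimal Gibbs mixing and sparse Besov rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heavy-tailed wavelet priors adapt to Besov smoothness in Gaussian white noise, where the posterior is a product measure. In density estimation, and in binary, Poisson or Gaussian regression with random design, the posterior is in general neither a product nor log-concave. We prove that it still satisfies the Efron–Stein inequality, with a constant independent of the sample size $n$ and of the number $N=n^{1-o(1)}$ of coefficients. The plain single-site Gibbs sampler therefore has a spectral gap of the optimal order $1/N$. Started from a histogram, it mixes in the optimal $O(N\log N)$ updates, which in regression cost $n(\log n)^{O(1)}$ operations. The truth need only be Hölder continuous of some positive order, and Student, horseshoe and spike-and-slab priors are covered. In contrast, for oversmoothed heavy-tailed priors, the whitened pCN algorithm started from the prior can need superpolynomial time. We also show that in these models the standard posterior attains near-minimax rates over Besov balls of continuous functions in every $L_{p'}$-loss, $1\le p'\le\infty$, including the sparse zone.

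## 1. Introduction

Wavelet thresholding owes its success to two properties. It is nearly minimax over a wide range of function classes and losses [17, 18], and it runs in nearly linear time. It is natural to ask whether a posterior distribution can have both properties in models where Bayes' formula gives nothing explicit.

Agapiou and Castillo [1] proposed Oversmoothed heavy-Tailed (OT) priors, which adapt to smoothness without hyperparameters or a search over submodels. Agapiou, Castillo and Egels [2] proved that these priors attain Besov rates in all $L_{p'}$-losses, $p'<\infty$, in white noise. They leave the extension to other models open. They also argue, without a theorem, that OT priors remain computationally tractable in such models, and they expect difficulties for spike-and-slab priors. Outside Gaussian sequence models, the rates in [1, 3] concern tempered posteriors, and the case of the standard posterior is raised again in [15]. For other priors, supremum norm rates in density estimation are obtained in [9, 10, 24].

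Existing sampling guarantees do not cover these posteriors. Nickl and Wang [25] and Altmeyer [4] obtain polynomial mixing times for Langevin algorithms, the latter in the models studied here. They use strongly log-concave priors, a good initial point and a log-concave approximation of the posterior. The Gibbs bounds of [5] also require log-concavity. For selection priors in Gaussian regression, the bounds of Yang, Wainwright and Jordan [28] and of Kim and Ročková [19] rely on the posterior concentrating on one model. This calls for a gap between large and small coefficients, which smoothness classes do not provide. The samplers of [12, 20, 23] dispense with such a gap, but are designed for Gaussian linear models. The Pólya tree posteriors of [10] are computed through conjugacy, for smoothness at most one.

This paper makes three contributions.

1. We prove that the single-site Gibbs sampler has the same order of spectral gap as for a product measure and, from a crude initial estimate, the same order of mixing time. To our knowledge, this is the first polynomial-time guarantee in these models for a non-conjugate posterior that adapts over Besov classes.
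2. We show that the choice of algorithm matters. For OT priors, a class of Metropolis algorithms containing whitened pCN can fail to reach any polynomial rate of estimation in polynomial time.
3. We extend the Besov rates of [2], for continuous truths, to the standard posterior in four models, in any dimension and up to $p'=\infty$.

*Wavelets.* Let $(\psi_\lambda)$ be a boundary-corrected tensor Daubechies basis of $L_2([0,1]^d)$ made of Lipschitz functions [13], with levels $|\lambda|\ge0$. Level $0$ consists of the coarsest scaling functions, rotated so that one of them is the constant $1$. We use the following standard properties.

- There are $\asymp2^{jd}$ indices at level $j$. Each $\psi_\lambda$ at that level is bounded by $C2^{jd/2}$, has Lipschitz constant at most $C2^{j(d/2+1)}$, and is supported in a cube $Q_\lambda$ of side $\asymp 2^{-j}$. Any cube of side $2^{-j}$ meets at most $C$ of these cubes.
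- The projection $K_j$ on levels $\le j$ preserves constants. Its kernel is bounded by $C2^{jd}$ and vanishes when $|x-y|>C2^{-j}$.

Call a deterministic sequence $\delta_n\ge0$ *negligible* if $\delta_n(\log n)^a\to0$ for every $a$. Let $\Lambda=\{\lambda:|\lambda|\le J\}$, $N=\#\Lambda\asymp2^{Jd}$ and $f_\theta=\sum_{\lambda\in\Lambda}\theta_\lambda\psi_\lambda$. We always choose $J=J_n$ so that
$$N/n\ \text{ is negligible},\qquad \log N/\log n\to1 .\tag{1}$$
An example is $N\asymp ne^{-\sqrt{\log n}}$. No knowledge of the smoothness is involved.

*Models.* In *regression*, we observe i.i.d. pairs $(X_i,Y_i)$, $i\le n$, where $X_i$ has an unknown density $w$ on $[0,1]^d$. Given $X_i=x$, the response has density $\exp\{yf_0(x)-b(f_0(x))\}$ with respect to a fixed measure. Here $b(u)=u^2/2$ (Gaussian), $b(u)=\log(1+e^u)$ (binary) or $b(u)=e^u$ (Poisson). With $\mu_n$ the empirical measure of the $X_i$, the log-likelihood is
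$$\ell(\theta)=\sum_{i=1}^nY_if_\theta(X_i)-n\int b(f_\theta)\,d\mu_n .\tag{2}$$
For a prior $\Pi=\bigotimes_{\lambda\in\Lambda}\pi_\lambda$, the posterior is $d\Pi_n\propto e^{\ell}d\Pi$.

In *density estimation*, the $X_i$ are i.i.d. with density $e^{f_0}$, and the model is $e^{f_\theta}/\int e^{f_\theta}$. The coefficient of the constant function cancels from this expression. We keep it as an auxiliary variable, with Lebesgue measure as its prior, and use (2) with $Y_i=1$, $b=\exp$, $w=1$ and $\mu_n$ equal to Lebesgue measure. Since $\int e^{nu-nze^u}du=(n-1)!\,(nz)^{-n}$, integrating out this variable gives exactly the usual posterior.

In all four models, $b''>0$ and $|b'''|\le b''$. Our standing assumption is that, for some $\gamma\in(0,1]$ and $F\ge1$,
$$\|f_0\|_{C^\gamma}\le F,\qquad\|w\|_{C^\gamma}\le F,\qquad w\ge1/F .\tag{3}$$

*Priors.* The laws $\pi_\lambda$ may depend on $n$. Let $I(x)=[x,x+n^{-1/2})$ and $L_j=\kappa(1+j)^\kappa$ for a fixed $\kappa\ge1$. We consider three conditions.

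- **(P1)** For all $\lambda\in\Lambda$ and $x,y\in\mathbb R$, $\ \pi_\lambda(I(y))\le\exp\{L_{|\lambda|}+\sqrt n|x-y|\}\,\pi_\lambda(I(x))$.
- **(P2)** For each fixed $\lambda$ and each bounded sequence $(x_n)$, the measure $E\mapsto\pi_\lambda(x_n+E/\sqrt n)/\pi_\lambda(I(x_n))$ converges to Lebesgue measure in total variation on compact sets.
- **(P3)** For all $a,\epsilon>0$ and large $n$, $\ \pi_\lambda(|t|>1/n)\le n^{-a}$ whenever $2^{|\lambda|}\ge n^\epsilon$.

Conditions (P1)–(P2) say that the prior is flat at the noise scale on any fixed level, and that it becomes spiky only gradually as the level grows. Condition (P3) provides shrinkage and is used only for the rates.

Lemma 7 checks all three conditions for the OT priors recommended in [2], namely
$$\theta_\lambda=\sigma_{|\lambda|}\zeta_\lambda,\qquad\sigma_j=2^{-j^{1+\nu}},\quad\nu>0,\tag{4}$$
where the $\zeta_\lambda$ are i.i.d. horseshoe, or Student with at least one degree of freedom. It also treats two further priors, given on the levels $j\ge\sqrt{\log n}$ by

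- a horseshoe with common scale $\tau_n$;
- a spike-and-slab law $(1-\tau_n)\delta_0+\tau_nh$, with $h$ Laplace or Student.

On lower levels $\tau_n$ is replaced by $1$, in the manner of Ray [26]. These two priors satisfy (P1)–(P2) if $e^{-(\log n)^C}\le\tau_n\le1$, and also (P3) if $\tau_n=o(n^{-a})$ for every $a$.

*Outline.* Section 2 contains the results on sampling and Section 3 the Besov rates. Section 4 is a discussion. All proofs are in Section 5.

## 2. Sampling from the posterior

### 2.1. Upper bounds for the Gibbs sampler

One step of the Gibbs sampler picks $\lambda\in\Lambda$ uniformly and redraws $\theta_\lambda$ from its posterior law given the other coordinates $\theta_{-\lambda}$. Let $\mathsf P$ be its kernel. Write $\theta^*_\lambda=\langle f_0,\psi_\lambda\rangle$, $\omega_\lambda=2^{-|\lambda|d/2}$ and
$$B(\eta)=\{\theta\in\mathbb R^\Lambda:\ |\theta_\lambda-\theta^*_\lambda|\le\eta\,\omega_\lambda\ \text{ for all }\lambda\}.$$
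This box contains the coefficient vector of every function within uniform distance $c\eta$ of $f_0$.

**Theorem 1.** *Consider any of the four models, and assume (3), (P1) and (P2). For large $n$ there is an event $\Omega_n$ with $P_{f_0}(\Omega_n)\ge1-1/n$ on which the following hold. The constants are independent of $n$ and uniform over (3).*

*(i) There is $c>0$ such that, for every $g\in L_2(\Pi_n)$,*
$$c\operatorname{Var}_{\Pi_n}(g)\le\sum_{\lambda\in\Lambda}E_{\Pi_n}\big[\operatorname{Var}_{\Pi_n}(g\mid\theta_{-\lambda})\big].$$
*Equivalently, $\mathsf P$ has spectral gap at least $c/N$.*

*(ii) Let $a>0$ and let $\eta_n$ be negligible. For large $n$ and all $t\ge C_aN\log n$,*
$$\sup_{\theta\in B(\eta_n)}\|\mathsf P^t(\theta,\cdot)-\Pi_n\|_{TV}\le n^{-a}.$$

*(iii) Start the chain $(\theta^{(t)})$ from the prior, taking the auxiliary variable uniform on $[0,1]$ in density estimation. For every $M>0$,*
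$$\|\mathrm{Law}(\theta^{(t)})-\Pi_n\|_{TV}\le\Pr(\|f_{\theta^{(0)}}\|_\infty>M)+e^{C_Mn-ct/N}.$$
*For the OT priors (4), this distance tends to zero at $t=n^2$.*

Parts (i) and (ii) are optimal up to constants. A function of one coordinate shows that the gap is at most $1/N$. For an atomless prior, a chain started at a point must update every coordinate, which takes about $N\log N$ steps.

Part (i) concerns the entire posterior, with no restriction to a neighbourhood of the truth. There is also no condition on signal strength. Under (3), polynomially many coefficients can lie at the detection threshold, where the conditional posterior has two separated modes.

The idea of the proof is as follows. Hölder continuity makes the interaction of a level-$j$ coefficient with the others decay like $2^{-\gamma j}$. A spike in the prior amplifies perturbations, but by (P1) only polynomially in $j$. Fine levels therefore contract as in Dobrushin's method [14, 27]. Coarse levels interact strongly, but there the sampler behaves like a randomised Gauss–Seidel iteration [21]. A separate argument shows that the chain cannot be trapped far from $f_0$.

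### 2.2. Computational cost

We assign unit cost to real arithmetic, elementary functions, uniform draws and evaluations of $\psi_\lambda$. For an interval $I$, we do the same for computing $\pi_\lambda(I)$ and drawing from $\pi_\lambda(\cdot\mid I)$.

**Proposition 1.** *Under the assumptions of Theorem 1, for every $a>0$ there is an algorithm whose output, on $\Omega_n$ and for large $n$, is within $n^{-a}$ of $\Pi_n$ in total variation. It does not use $\gamma$, $F$ or $w$. Its expected cost is at most $n(\log n)^C$ in the three regression models, and polynomial in $n$ in density estimation.*

The algorithm performs $\lfloor N\log^2n\rfloor$ Gibbs updates from a histogram estimate. The higher cost in density estimation comes only from computing the integral in (2).

### 2.3. Lower bound for prior-reversible proposals

Call a Metropolis algorithm *prior-reversible* if it proposes a new state by moving the coordinates independently, each with a $\pi_\lambda$-reversible kernel, and accepts with probability $1\wedge(\text{likelihood ratio})$. The kernels may depend on the data, the iteration and the past acceptance decisions. This class includes the whitened preconditioned Crank–Nicolson (pCN) algorithm with arbitrary step sizes, a standard tool for non-Gaussian series priors [11, 16].

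**Theorem 2.** *Consider binary regression, or density estimation without the auxiliary variable, with an OT prior (4). Let $s>0$ and let $f_0$ have coefficients $2^{-|\lambda|(s+d/2)}$ for $|\lambda|\ge1$. Start a prior-reversible algorithm from the prior. For large $n$, any data and any $T\ge n$, with probability at least $1-Cn^{-1/2}$,*
$$\min_{t\le T}\ \inf_{u\in\mathbb R}\|f_{\theta^{(t)}}+u-f_0\|_2\ge\exp\{-C(\log T)^{1/(1+\nu)}\}.$$

Thus polynomially many iterations give no polynomial rate. By Theorem 3 below, for a small $c>0$ the total variation distance to the posterior still tends to $1$ after $\exp\{c(\log n)^{1+\nu}\}$ iterations. From a prior draw, the Gibbs sampler needs at most $n^2$. For cold-start lower bounds of a different nature, with Gaussian priors, see [6].

## 3. Sparse Besov rates for the standard posterior

For $s>0$ and $1\le p\le\infty$, let
$$B^s_{p\infty}(F)=\Big\{f:\ \sup_{j\ge0}\,2^{j(s+d/2-d/p)}\big\|(\langle f,\psi_\lambda\rangle)_{|\lambda|=j}\big\|_{\ell_p}\le F\Big\}.$$
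This contains the ball $B^s_{pq}(F)$ for every $q$, and is the usual Besov ball if the wavelets are regular enough. If $s>d/p$, it is bounded in $C^\gamma$ for $\gamma=\min(s-d/p,1/2)$. Set
$$s'=s-\frac dp+\frac d{p'},\qquad r=\min\Big\{\frac s{2s+d},\ \frac{s'}{2s+d-2d/p}\Big\}.$$

**Theorem 3.** *Consider any of the four models, with $w$ as in (3), and assume (P1) and (P3). Let $p,p'\in[1,\infty]$ and $s>d/p$. There is $D>0$ such that, uniformly over truths $f_0\in B^s_{p\infty}(F)$,*
$$E_{f_0}\Pi_n\big[\|f_\theta-f_0\|_{p'}>(\log n)^Dn^{-r}\big]\to0 .$$
*In density estimation, the same rate holds for $\|e^{f_\theta}/\int e^{f_\theta}-e^{f_0}\|_{p'}$.*

This is the usual minimax exponent [17, 18]. The second term of the minimum applies in the sparse zone $p'>p(2s+d)/d$. Under (P2), the conclusion passes to the output of Proposition 1. In regression, one posterior draw therefore matches wavelet thresholding in both accuracy and running time, up to logarithmic factors.

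## 4. Discussion

The results confirm the expectation in [2] that OT posteriors are tractable beyond white noise, provided the sampler can jump between the modes of a coordinate. They also show that spike-and-slab posteriors are equally tractable in these models, once the coarsest levels are left unshrunk.

The results have several limits. They are asymptotic, and we have not optimised constants or logarithms. Unlike the white noise theorem of [2], they exclude discontinuous truths, because continuity is what makes the Fisher information nearly diagonal. Theorem 1 does not cover a horseshoe with scale $n^{-a}$ on *all* levels. Finally, the global argument uses concavity of the log-likelihood, so nonlinear inverse problems would need other ideas.

## 5. Proofs

### 5.1. Notation

Throughout, $n$ is large. The constants $c,C$, and those implicit in $\lesssim$, do not depend on $n$ or the data. The symbol $\delta_n$ denotes a negligible sequence that may change from line to line and may depend on the radius of the box under consideration. For $v\in\mathbb R^\Lambda$, let $|v|=(|v_\lambda|)_\lambda$ and
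$$\|v\|_{(q)}=\Big(\sum_\lambda\omega_\lambda^{2-q}|v_\lambda|^q\Big)^{1/q},\qquad\|v\|_{(\infty)}=\max_\lambda|v_\lambda|/\omega_\lambda .$$
Bounded overlap of the supports and $\sum_{|\lambda|=j}\omega_\lambda^2\lesssim1$ give
$$\|f_v\|_q\lesssim J\|v\|_{(q)},\qquad\|v\|_{(1)}\lesssim\sqrt J\|v\|_{(2)}\lesssim J\|v\|_{(\infty)} .\tag{5}$$

Let $\Gamma_{\lambda\mu}=2^{-||\lambda|-|\mu||d/2}\,\mathbf 1\{Q_\lambda\cap Q_\mu\ne\emptyset\}$. At most $C2^{(j-|\lambda|)_+d}$ cubes of level $j$ meet $Q_\lambda$, so
$$\sum_{|\mu|=j}\Gamma_{\lambda\mu}\omega_\mu\lesssim\omega_\lambda\qquad\text{for all }j,\lambda .\tag{6}$$
By Schur's test, a symmetric matrix $M$ with $\sum_\mu|M_{\lambda\mu}|\omega_\mu\le a\omega_\lambda$ for all $\lambda$ has norm at most $a$ for every $\|\cdot\|_{(q)}$. In particular, $\Gamma$ has norm $\lesssim J$.

Define
$$S=\frac{\nabla\ell}n,\qquad H_{\lambda\mu}(\theta)=\int\psi_\lambda\psi_\mu b''(f_\theta)\,d\mu_n,\qquad A_{\lambda\mu}=\int\psi_\lambda\psi_\mu b''(f_0)w\,dx,$$
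so that $H=-\nabla^2\ell/n$. Put
$$\|v\|_A^2=\langle v,Av\rangle,\qquad D_\lambda(v)=-A_{\lambda\lambda}^{-1}\sum_{\mu\ne\lambda}A_{\lambda\mu}v_\mu .$$

Partition $[0,1]^d$ into cubic *cells* $\Delta$ of side $1/k$, where $k=\lceil(nN)^{1/(2d)}\rceil$. By (1), both $2^J/k$ and $k^d/n$ are negligible. Let
$$Z(\varphi)=\frac1n\sum_iY_i\varphi(X_i)-\int\varphi\,b'(f_0)\,d\mu_n .$$
The event $\Omega_n$ is defined by
$$\Big|\mu_n(\Delta)-\int_\Delta w\Big|\le C\sqrt{\frac{\log n}{nk^d}},\qquad|Z(\varphi)|\le C\sqrt{\frac{\log n}n},\tag{7}$$
for all cells $\Delta$ and all $\varphi$ of the form $\psi_\lambda$, $\lambda\in\Lambda$, or $k^{d/2}\mathbf 1_\Delta$. Its probability is bounded in Lemma 1. Except in that lemma and in Section 5.4, we work on $\Omega_n$. There, $\mu_n(Q)\lesssim\operatorname{vol}(Q)$ for every cube of side at least $1/k$.

Finally, let $m=(\log n)^{\kappa+2}$, so that $e^{L_J-m}=o(n^{-a})$ for every $a$. Define
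$$G_\lambda=\big\{\theta:\ |\partial_\lambda\ell(t,\theta_{-\lambda})|\le2\sqrt n\ \text{ for some $t$ with }|t-\theta_\lambda|\le m/\sqrt n\big\},\qquad G=\bigcap_\lambda G_\lambda .$$
The lemmas used below are proved in Section 5.6, independently of the theorems.

### 5.2. Proof of Theorem 1

**Part (ii).** By Lemma 4, $\Pi_n(G^c)\lesssim Ne^{L_J-m}$, and we may enlarge $\eta_n$ so that $G\subset B(\eta_n)$. Run one chain from $\theta\in B(\eta_n)$ and another from $\Pi_n$, updating the same coordinate at each step. Let $T=\lceil C_0N\log n\rceil$, with $C_0$ to be chosen. Let $\varsigma$ be the first time that either chain is outside the box $B(\eta_n')$ of Lemma 6. That lemma gives $\Pr(\varsigma\le2T)=o(n^{-a})$.

*First phase: contraction.* Up to time $T\wedge\varsigma$, use the coupling of Lemma 5(b). Let $v$ be the difference of the two states. An update of $\lambda$ replaces $v_\lambda$ by $D_\lambda(v)+e_\lambda$, where, conditionally on the past,
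$$E|e_\lambda|\le\varepsilon_{|\lambda|,n}|D_\lambda(v)|+\delta_n(\Gamma|v|)_\lambda .$$

Fix a large constant $j_*$. We maintain a decomposition $v=y+z$ with $z_\lambda=0$ for $|\lambda|\le j_*$, starting from $z=0$. When $\lambda$ is updated, set
$$(y_\lambda^+,z_\lambda^+)=\begin{cases}\big(D_\lambda(y),\ D_\lambda(z)+e_\lambda\big),&|\lambda|>j_*,\\ \big(D_\lambda(y)+D_\lambda(z)+e_\lambda,\ 0\big),&|\lambda|\le j_* .\end{cases}$$
Choose a constant $c_*>0$ with $c_*\sqrt{A_{\lambda\lambda}}\le\omega_\lambda$ for $|\lambda|\le j_*$, and let
$$V=c_*\|y\|_A+\|z\|_{(1)} .$$

Replacing $y_\lambda$ by $D_\lambda(y)$ decreases $\|y\|_A^2$ by $(Ay)_\lambda^2/A_{\lambda\lambda}$. For $y\ne0$, it therefore decreases $\|y\|_A$ by at least $(Ay)_\lambda^2/(2A_{\lambda\lambda}\|y\|_A)$. By Lemma 2(a), these amounts sum over $\lambda$ to at least $c\|y\|_A$. In both cases of the update, the term $D_\lambda(z)+e_\lambda$ adds at most $\omega_\lambda|D_\lambda(z)+e_\lambda|$ to $V$. Averaging over $\lambda$ gives
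$$N\,E[V^+-V]\le-cc_*\|y\|_A-\|z\|_{(1)}+\Sigma_1+\Sigma_2+\Sigma_3,$$
where
$$\Sigma_1=\sum_\lambda\omega_\lambda(1+\varepsilon_{|\lambda|,n})|D_\lambda(z)|,\qquad\Sigma_2=\sum_\lambda\omega_\lambda\varepsilon_{|\lambda|,n}|D_\lambda(y)|,\qquad\Sigma_3=\delta_n\big\|\Gamma|v|\big\|_{(1)} .$$

Recall from Lemma 5 that $\varepsilon_{j,n}\lesssim L_j^2$, and that $\varepsilon_{j,n}\to0$ for fixed $j$. By Lemma 2(a) and (6),
$$\Sigma_1\le C\sum_{|\mu|>j_*}\omega_\mu|z_\mu|\sum_{j\ge0}L_j^2\,2^{-\gamma(j\vee|\mu|)}\le\tfrac14\|z\|_{(1)}$$
once $j_*$ is large enough. This fixes $j_*$ and $c_*$. Since $\sum_{|\mu|=j'}\omega_\mu|y_\mu|\lesssim\|y\|_A$, the same bounds and dominated convergence give
$$\Sigma_2\lesssim\|y\|_A\sum_{j,j'\le J}\varepsilon_{j,n}2^{-\gamma(j\vee j')}=o(1)\,\|y\|_A .$$
By (5), $\Sigma_3\lesssim\delta_nJ^{3/2}V=o(1)V$. Hence $E[V^+]\le(1-c/N)V$ before time $\varsigma$. On $\{\varsigma>0\}$ we have $V_0\le1$ by (5), so
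$$E\big[V_T\mathbf 1\{\varsigma>T\}\big]\le e^{-cT/N}\le n^{-cC_0}.$$

*Second phase: coalescence.* For the next $T$ steps, couple the two conditional laws maximally. A successful step sets $v_\lambda=0$. As long as all steps succeed, therefore,
$$\sum_\mu|v_\mu|\le C\sqrt N\,V_T\le nV_T .$$
By Lemma 5(c), the next step before $\varsigma$ then fails with probability at most $n^2V_T$. If all steps succeed and every coordinate is selected, the chains agree at time $2T$. Thus
$$\|\mathsf P^{2T}(\theta,\cdot)-\Pi_n\|_{TV}\le\Pr(\varsigma\le2T)+Tn^{2-cC_0}+Ne^{-T/N}\le n^{-a}$$
for $C_0$ large. The distance to stationarity is non-increasing in time, which proves (ii).

**Part (i).** We first bound the time spent outside $G$. The argument is in the spirit of the locally stationary distributions of [22]. Norms and inner products are those of $L_2(\Pi_n)$. Let $E_\lambda$ be conditional expectation given $\theta_{-\lambda}$. Then $\mathsf P=N^{-1}\sum_\lambda E_\lambda$ is self-adjoint and positive semidefinite.

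Lemma 4 gives $E_\lambda\mathbf 1_{G_\lambda^c}\le Ce^{L_J-m}\le1/(4N)$ everywhere. If $g$ vanishes on $G$, it follows that
$$\|g\|^2\le\sum_\lambda\|g\mathbf 1_{G_\lambda^c}\|^2\le2\sum_\lambda\|g-E_\lambda g\|^2+2\sum_\lambda\|(E_\lambda g)\mathbf 1_{G_\lambda^c}\|^2\le2N\langle g,(I-\mathsf P)g\rangle+\tfrac12\|g\|^2 .$$
The killed operator $\mathsf P_0=\mathbf 1_{G^c}\mathsf P\mathbf 1_{G^c}$ therefore has norm at most $1-1/(4N)$.

Take $T\asymp N\log n$ with $T\ge2N\log n$, large enough for (ii) to hold on $G$ with $a=1$. Let $\tau_G$ be the hitting time of $G$, and now let $g$ be any centred element of $L_2(\Pi_n)$. Splitting according to whether $\tau_G>T$ gives
$$\mathsf P^{2T}g=\mathsf P_0^T\mathsf P^Tg+\mathsf Rg,\qquad\mathsf R(\theta,\cdot)=\Pr\nolimits_\theta(\theta^{(2T)}\in\cdot\,,\ \tau_G\le T)-\Pr\nolimits_\theta(\tau_G\le T)\,\Pi_n .$$
By the strong Markov property and (ii), the variation measure $|\mathsf R|(\theta,\cdot)$ has mass at most $2/n$. It is also dominated by $\mathsf P^{2T}(\theta,\cdot)+\Pi_n$. Cauchy–Schwarz gives $(\mathsf Rg)^2\le(2/n)(\mathsf P^{2T}g^2+\|g\|^2)$, so $\|\mathsf Rg\|\le2n^{-1/2}\|g\|$. Consequently
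$$\|\mathsf P^{2T}g\|\le\big(e^{-T/(4N)}+2n^{-1/2}\big)\|g\|\le3n^{-1/2}\|g\| .$$
By self-adjointness, the norm of $\mathsf P$ on centred functions is at most $(3n^{-1/2})^{1/(2T)}\le1-c/N$.

**Part (iii).** By Lemma 4, $\ell$ has a maximiser $\hat\theta$ with $\|f_{\hat\theta}\|_\infty\lesssim1$. A Taylor expansion at $\hat\theta$ gives $\ell(\hat\theta)-\ell(\theta)\le C_Mn$ when $\|f_\theta\|_\infty\le M$. Moreover $\int e^\ell d\Pi\lesssim e^{\ell(\hat\theta)}$. In density estimation, this holds because the integral of $e^\ell$ over the auxiliary variable is $(n-1)!\,e^nn^{-n}\lesssim1$ times its maximum over that variable.

The initial law restricted to $\{\|f_\theta\|_\infty\le M\}$ therefore has density at most $e^{C_Mn}$ with respect to $\Pi_n$. Applying (i) to this density proves the bound. For the priors (4), the Borel–Cantelli lemma shows that $\sum_{j\ge0}2^{jd/2}\sigma_j\max_{|\lambda|=j}|\zeta_\lambda|$ is almost surely finite. Hence $\|f_{\theta^{(0)}}\|_\infty$ is tight, and the last claim follows from $N=o(n)$. ∎

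### 5.3. Proof of Proposition 1

*Initial point.* For each cell $\Delta$, with centre $x_\Delta$, define $g_\Delta$ and then $\theta^{(0)}$ by
$$b'(g_\Delta)=\frac{\sum_{i:X_i\in\Delta}Y_i}{n\mu_n(\Delta)},\qquad\theta^{(0)}_\lambda=k^{-d}\sum_\Delta g_\Delta\psi_\lambda(x_\Delta).$$
By (7) and (3), $g_\Delta$ is well defined on $\Omega_n$, and $|g_\Delta-f_0|\le\delta_n$ on $\Delta$. The Lipschitz bound on $\psi_\lambda$ gives $|\theta_\lambda^{(0)}-\theta^*_\lambda|\lesssim(\delta_n+2^J/k)\,\omega_\lambda$. Theorem 1(ii) and Lemma 6 therefore apply to $\lfloor N\log^2n\rfloor$ updates from $\theta^{(0)}$. Computing $\theta^{(0)}$ costs $O(nJ)$.

*One update.* Let $l(t)=\ell(t,\theta_{-\lambda})$, with $\theta$ in the box of Lemma 6. By Lemma 5(a), bisection on $[\theta_\lambda-1,\theta_\lambda+1]$ locates the maximiser of $l$ to within $n^{-1/2}$, using $O(\log n)$ evaluations of $l'$. The window of radius $2m/\sqrt n$ around the point found has conditional probability at least $1-Ce^{L_J-m}$. On this window, $|l'|\lesssim m\sqrt n$.

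Cut the window into $\lceil m^3\rceil$ equal intervals $I$, with midpoints $t_I$. The oscillation of $l$ on each is at most $1$. Choose $I$ with probability proportional to $\pi_\lambda(I)e^{l(t_I)}$, draw $t\sim\pi_\lambda(\cdot\mid I)$, and accept with probability $e^{l(t)-l(t_I)-1}\ge e^{-2}$. Stop after at most $\lceil m\rceil$ trials. An accepted draw has exactly the conditional law restricted to the window. The total variation errors, summed over all updates, are $o(n^{-a})$ for every $a$.

*Cost.* In regression, store the values $f_\theta(X_i)$, and let $n_\lambda=\#\{i:X_i\in Q_\lambda\}$. Evaluating $l(t)-l(\theta_\lambda)$ or $l'(t)$, or refreshing the stored values, costs $O(1+n_\lambda)$. Since $\sum_\lambda n_\lambda\lesssim nJ$, one update has expected cost at most $(\log n)^Cn/N$.

In density estimation, each evaluation requires the integral of a function whose supremum and Lipschitz constant are polynomial in $n$. Riemann sums give any inverse polynomial accuracy at polynomial cost, which suffices in the steps above. ∎

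### 5.4. Proof of Theorem 2

Let $j$ be the smallest integer with $\sigma_j\le T^{-6}$, so that $j\asymp(\log T)^{1/(1+\nu)}$. Consider an auxiliary algorithm with the same proposal rules, whose acceptance step evaluates the likelihood with all coefficients of level $\ge j$ set to zero.

The decisions of this algorithm are independent of those coefficients. Conditionally on the decisions, each such coefficient and each value proposed for it therefore has law $\pi_\lambda$. Since $\pi_\lambda(|t|>T^{-3})\lesssim T^{-3}$, all these values are bounded by $T^{-3}$ up to time $T$, except with probability $O(NT^{-2})$.

In both models the log-likelihood is $2n$-Lipschitz in $f$ for the supremum norm. While the preceding bound holds, the true and auxiliary acceptance probabilities thus differ by $O(n\sqrt N\,T^{-3})$. Run both algorithms with the same random numbers. Except with probability $O(n^{3/2}T^{-2})=O(n^{-1/2})$, they coincide up to time $T$ and the bound holds.

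On this event, for every $t\le T$ and every constant $u$, level $j$ alone gives
$$\|f_{\theta^{(t)}}+u-f_0\|_2^2\gtrsim2^{jd}\big(2^{-j(s+d/2)}-T^{-3}\big)^2\gtrsim2^{-2js}.$$
If $j>J$, the coefficients of level $j$ vanish and the same inequality holds. ∎

### 5.5. Proof of Theorem 3

The case $p'<p$ follows from the case $p'=p$, so assume $p'\ge p$. We read $p/p'$ as $1$ if both are infinite. Call $\lambda$ *fine* if $2^{|\lambda|}\ge n^{1/(2s+d)}$, and *coarse* otherwise. Let $\tau=R\sqrt{\log n/n}$ for a large constant $R$. Let $\hat t_\lambda$ be the maximiser of $\ell(\cdot,\theta_{-\lambda})$.

*Thresholding.* Let $\lambda$ be fine. Condition on a value of $\theta_{-\lambda}$ compatible with the box of Lemma 4, and suppose that $|\hat t_\lambda|\le\tau$. By Lemma 5(a), $\ell(t,\theta_{-\lambda})$ is within $CR^2\log n$ of its maximum for $|t|\le1/n$. By (P3), the conditional probability that $|\theta_\lambda|>1/n$ is at most
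$$n^{CR^2}\,\frac{\pi_\lambda(|t|>1/n)}{\pi_\lambda(|t|\le1/n)}\le n^{-2}.$$
Hence, with posterior probability $1-o(1)$, we have $\theta\in G$ and
$$|\theta_\lambda|>1/n\ \Longrightarrow\ |\hat t_\lambda|>\tau\qquad\text{for every fine }\lambda .\tag{8}$$
Fix such a $\theta$, and put $u=\theta-\theta^*$.

*An oracle inequality.* We have $S_\lambda(\theta^*)=Z(\psi_\lambda)+\rho_\lambda$, where
$$\rho_\lambda=\int\psi_\lambda\{b'(f_0)-b'(K_Jf_0)\}\,d\mu_n .\tag{9}$$
Let $\chi_\lambda=|\rho_\lambda|+\delta_n(\Gamma|u|)_\lambda$. Lemma 4 gives $|S_\lambda(\theta)|\lesssim m/\sqrt n$. The expansion (14) below then gives
$$|(Au)_\lambda|\lesssim m\tau+\chi_\lambda\qquad\text{for every }\lambda .\tag{10}$$

For fine $\lambda$ and $\mu\ne\lambda$, Lemma 2(a) gives $|A_{\lambda\mu}|\le\delta_n\Gamma_{\lambda\mu}$. Apply (14) at $(\hat t_\lambda,\theta_{-\lambda})$, where $S_\lambda$ vanishes. For $R$ large, this yields $|\hat t_\lambda-\theta^*_\lambda|\le\tau/2+C\chi_\lambda$.

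Set $o_\lambda=\tau$ for coarse $\lambda$, and $o_\lambda=(|\theta^*_\lambda|\wedge\tau)+1/n$ for fine $\lambda$. We claim that
$$|(Au)_\lambda|\lesssim m(o_\lambda+\chi_\lambda).$$

- If $\lambda$ is coarse or $|\theta_\lambda^*|\ge\tau$, this follows from (10).
- Otherwise, if $|\theta_\lambda|>1/n$, then (8) gives $\tau/2\le|\theta^*_\lambda|+C\chi_\lambda$, and (10) again suffices.
- In the remaining case $|u_\lambda|\le o_\lambda$, and $|(Au)_\lambda|\lesssim|u_\lambda|+\chi_\lambda$ because $\lambda$ is fine.

Now apply Lemma 2(c). The contribution of $\delta_n\Gamma|u|$ is at most $CmJ^{3/2}\delta_n\|u\|_{(p')}$ and can be absorbed on the left. We obtain
$$\|u\|_{(p')}\lesssim m\sqrt J\,\big(\|o\|_{(p')}+\|\rho\|_{(p')}\big).\tag{11}$$

*The oracle term.* This is the classical computation for thresholding [17, 18]. The coarse levels and the terms $1/n$ contribute at most $n^{-s/(2s+d)}$, up to logarithms. The terms $|\theta^*_\lambda|\wedge\tau$ at a fine level $j$ contribute at most a constant times
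$$\min\Big\{(2^{jd/2}\tau)^{1-p/p'}2^{-jsp/p'},\ 2^{-js'}\Big\}.$$
The first expression is geometric in $j$. If it is non-increasing, evaluate it at $2^j=n^{1/(2s+d)}$, which gives $n^{-s/(2s+d)}$ up to logarithms. If it is increasing, use it up to $2^j=n^{1/(2s+d-2d/p)}$ and use the second expression beyond. This gives $n^{-s'/(2s+d-2d/p)}$ up to logarithms. In both cases $\|o\|_{(p')}\le(\log n)^Cn^{-r}$.

*Truncation.* On each dyadic cube of side $2^{-J}$, let $\bar f$ equal the supremum of $|f_0-K_Jf_0|$ over that cube. Each $Q_\mu$ with $|\mu|>J$ meets a bounded number of these cubes. Therefore
$$\|\bar f\|_{p'}\lesssim2^{-Jd/p'}\sum_{j>J}2^{jd/2}\big\|(\theta^*_\mu)_{|\mu|=j}\big\|_{\ell_{p'}}\lesssim2^{-Js'}\le n^{-r},$$
where the last step uses (1) and $r<s'/d$.

By (7) and (9), $|\rho_\lambda|/\omega_\lambda$ is at most a constant times the average of $\bar f$ over the dyadic cubes meeting $Q_\lambda$. Jensen's inequality and bounded overlap give $\|\rho\|_{(p')}\lesssim J\|\bar f\|_{p'}$. Combining these bounds with (11) and (5) proves the rate for $f_\theta-f_0=f_u-(f_0-K_Jf_0)$. The statement for densities follows because $\|f_\theta-f_0\|_\infty\le1$ on $G$ and $\int e^{f_0}=1$. ∎

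### 5.6. Technical lemmas

**Lemma 1.** *If $C$ in (7) is large enough, then $P_{f_0}(\Omega_n)\ge1-1/n$.*

*Proof.* The first bound in (7) follows from Bernstein's inequality, since $n/(k^d\log n)\to\infty$. When it holds, each $\varphi$ in (7) satisfies $\int\varphi^2d\mu_n\lesssim1$ and $\|\varphi\|_\infty\sqrt{\log n/n}\le1$. In density estimation, Bernstein's inequality also gives the second bound. In regression, for $t=\pm\sqrt{\log n/n}$,
$$\log E\big[e^{tnZ(\varphi)}\mid X_1,\dots,X_n\big]=n\int\{b(f_0+t\varphi)-b(f_0)-t\varphi b'(f_0)\}\,d\mu_n\lesssim\log n ,$$
and Markov's inequality applies. Conclude by a union bound over $O(n)$ events. ∎

**Lemma 2 (The information is nearly diagonal).**

*(a) The eigenvalues of $A$ lie in $[c,C]$, and $|A_{\lambda\mu}|\lesssim2^{-\gamma(|\lambda|\vee|\mu|)}\Gamma_{\lambda\mu}$ for $\lambda\neq\mu$.*

*(b) For every $\theta\in\mathbb R^\Lambda$,*
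$$|H_{\lambda\mu}(\theta)-A_{\lambda\mu}|\lesssim\big(\delta_n+e^{\|f_\theta-f_0\|_\infty}-1\big)\Gamma_{\lambda\mu}.\tag{12}$$

*(c) For $1\le q\le\infty$, $\ \|A^{-1}v\|_{(q)}\lesssim\sqrt J\|v\|_{(q)}$.*

*(d) $\|S(\theta^*)\|_{(\infty)}\le\delta_n$.*

*Proof.* (a) The function $W=b''(f_0)w$ is $\gamma$-Hölder and bounded above and away from zero. This gives the eigenvalue bounds. Suppose $|\lambda|\ge|\mu|$, $\lambda\ne\mu$, and pick $x_\lambda$ in the support of $\psi_\lambda$. By orthogonality, $A_{\lambda\mu}=\int\psi_\lambda\psi_\mu(W-W(x_\lambda))$. The claim follows from $\int|\psi_\lambda\psi_\mu|\lesssim\Gamma_{\lambda\mu}$.

(b) Again let $|\lambda|\ge|\mu|$. The function $\psi_\lambda\psi_\mu b''(f_0)$ is bounded by $C(\omega_\lambda\omega_\mu)^{-1}$. Its oscillation on a cell is at most $C(\omega_\lambda\omega_\mu)^{-1}(2^J/k+k^{-\gamma})$. The cells meeting $Q_\lambda$ have total volume $\lesssim\omega_\lambda^2$, and $|\mu_n(\Delta)-\int_\Delta w|\le\delta_nk^{-d}$ by (7). Summing over cells, its integrals against $\mu_n$ and $w\,dx$ differ by at most $\delta_n\Gamma_{\lambda\mu}$.

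Finally, $\int|\psi_\lambda\psi_\mu|d\mu_n\lesssim\Gamma_{\lambda\mu}$, and $|b'''|\le b''$ gives $|b''(f_\theta)-b''(f_0)|\le b''(f_0)(e^{|f_\theta-f_0|}-1)$.

(c) By (a) and (6), there is a constant $j_1$ such that
$$\sum_{\mu\ne\lambda}|A_{\lambda\mu}|\omega_\mu\le\tfrac14A_{\lambda\lambda}\omega_\lambda\qquad\text{for }|\lambda|>j_1 .\tag{13}$$
For these $\lambda$, $|v_\lambda|/\omega_\lambda\le C\|Av\|_{(\infty)}+\frac14\|v\|_{(\infty)}$. For $|\lambda|\le j_1$,
$$|v_\lambda|/\omega_\lambda\lesssim\|v\|_{(2)}\lesssim\|Av\|_{(2)}\lesssim\sqrt J\|Av\|_{(\infty)} .$$
This proves (c) for $q=\infty$, that is, $\sum_\mu|(A^{-1})_{\lambda\mu}|\omega_\mu\lesssim\sqrt J\omega_\lambda$. Schur's test gives the other values of $q$.

(d) Use (7), (9) and $\|f_0-K_Jf_0\|_\infty\lesssim2^{-J\gamma}$. ∎

If $\eta_n$ is negligible, then $\|f_\theta-f_0\|_\infty\le\delta_n$ on $B(\eta_n)$ by (5). Hence the eigenvalues of $H$ lie in $[c,C]$ on this box. Averaging $H$ along a segment gives
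$$S(\theta)=S(\theta^*)-\bar H\,(\theta-\theta^*),\qquad|\bar H_{\lambda\mu}-A_{\lambda\mu}|\le\delta_n\Gamma_{\lambda\mu},\qquad\theta\in B(\eta_n).\tag{14}$$

**Lemma 3.** *Let $\pi$ satisfy (P1) with constant $L$. Let $l$ be concave and $C^1$, with $0<\int e^l d\pi<\infty$. Then $U=\{t:|l'(t)|\le2\sqrt n\}$ is a non-empty interval. Under the probability measure proportional to $e^ld\pi$,*
$$\Pr\big(\operatorname{dist}(t,U)>x/\sqrt n\big)\le Ce^{L-x},\qquad x\ge0 .$$

*Proof.* If $U$ were empty, then either $l'>2\sqrt n$ everywhere or $l'<-2\sqrt n$ everywhere. Condition (P1) would then make $\int e^ld\pi$ infinite.

Suppose that $t_-=\inf U$ is finite, and let $I_i=I(t_--i/\sqrt n)$ for $i\ge1$. To the left of $t_-$ we have $l'\ge2\sqrt n$, so $\sup_{I_i}l\le\inf_{I_1}l-2(i-2)$ for $i\ge2$. By (P1), $\pi(I_i)\le e^{L+i-1}\pi(I_1)$. Hence $\Pr(I_i)\le e^{L+3-i}$. Sum over $i>x$, and argue in the same way to the right of $U$. ∎

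The next lemma turns these coordinatewise bounds into uniform closeness to the truth. Inversion of the moment map is used in a similar way by Barron and Sheu [7], with Euclidean norms.

**Lemma 4 (Localisation).** *There is a negligible $\eta_n^*$ such that $B(\eta^*_n)$ contains $G$ and a maximiser of $\ell$. On $G$, $\max_\lambda|S_\lambda(\theta)|\lesssim m/\sqrt n$. For every $\lambda$ and every $\theta_{-\lambda}$,*
$$\Pi_n(G_\lambda^c\mid\theta_{-\lambda})\le Ce^{L_J-m}.$$

*Proof. Step 1: the score is small on $G$.* Let $\theta\in G$ and $M=\max_\lambda H_{\lambda\lambda}(\theta)<\infty$. Moving one coordinate by at most $m/\sqrt n$ changes $f_\theta$ uniformly by at most $Cm\sqrt{N/n}\le1$. It therefore changes $b''(f_\theta)$ by a factor of at most $e$. By the definition of $G$,
$$\max_\lambda|S_\lambda(\theta)|\lesssim(1+M)\,m/\sqrt n .\tag{15}$$
If $b''$ is bounded, then $M\lesssim1$.

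Otherwise $b=\exp$. For a measure $\varrho$, write $K_j\varrho=\sum_{|\mu|\le j}\psi_\mu\int\psi_\mu d\varrho$. Take $\varrho=e^{f_\theta}\mu_n$ and $\varrho_0=e^{f_0}\mu_n$, so that $\int\psi_\mu\,d(\varrho-\varrho_0)=Z(\psi_\mu)-S_\mu(\theta)$. The kernel bounds give $\|K_j\varrho_0\|_\infty\lesssim1$. Thus, by (7) and (15),
$$\|K_j\varrho\|_\infty\lesssim1+m\sqrt{N/n}\,(1+M),\qquad j\le J .$$

For $|\lambda|=j$, pick $x_\lambda\in Q_\lambda$ and let $\varphi(x)=\exp(-\epsilon2^j|x-x_\lambda|)$. Since $K_j$ is local and preserves constants,
$$|K_j\varphi-\varphi|\le C(e^{C\epsilon}-1)\varphi\le\varphi/2$$
for a small constant $\epsilon$. As $\varrho$ is a positive measure,
$$H_{\lambda\lambda}(\theta)\lesssim2^{jd}\int\varphi\,d\varrho\le2^{jd+1}\int K_j\varphi\,d\varrho=2^{jd+1}\int\varphi\,K_j\varrho\,dx\lesssim\|K_j\varrho\|_\infty .$$
Hence $M\lesssim1+o(1)M$, and again $M\lesssim1$. In all models, (15) now gives the stated bound on the score, and $\|S(\theta)\|_{(\infty)}\lesssim m\sqrt{N/n}$.

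*Step 2: inversion.* Let $\delta_n^*>0$ be a negligible bound for $\|S\|_{(\infty)}$ on $G\cup\{\theta^*\}$, and put $\eta_n^*=J\delta_n^*$. For $\|y\|_{(\infty)}\le\delta^*_n$, consider
$$\Phi(\theta)=\theta+A^{-1}(S(\theta)-y).$$
By Lemma 2, its derivative $A^{-1}(A-H)$ has $\|\cdot\|_{(\infty)}$-operator norm at most $1/2$ on $B(\eta^*_n)$. Also $\|\Phi(\theta^*)-\theta^*\|_{(\infty)}\le\eta_n^*/2$. So $\Phi$ has a fixed point in this box, at which $S=y$.

This point maximises the concave function $\ell-n\langle y,\cdot\rangle$, and the Hessian there is negative definite. It is therefore the only solution of $S=y$ in all of $\mathbb R^\Lambda$. Taking $y=S(\theta)$ for $\theta\in G$, and then $y=0$, proves the first assertion.

In particular, $\ell$ is bounded above. The integral over the auxiliary variable is explicit, so the posterior and all its one-dimensional conditional laws are proper. The last assertion is Lemma 3 with $x=m$. ∎

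**Lemma 5 (Conditional laws).** *Let $\eta_n$ be negligible, $\theta,\theta'\in B(\eta_n)$, $v=\theta'-\theta$ and $|\lambda|=j$. For $\alpha\in[0,1]$, let*
$$l_\alpha(t)=(1-\alpha)\ell(t,\theta_{-\lambda})+\alpha\ell(t,\theta'_{-\lambda}),\qquad d\mathbb Q_\alpha\propto e^{l_\alpha}d\pi_\lambda .$$

*(a) We have $-l_\alpha''\asymp n$ on $\{|t-\theta^*_\lambda|\le\omega_\lambda\}$. The function $l_\alpha$ has a unique maximiser $\hat t$, and $|\hat t-\theta^*_\lambda|\le\delta_n\omega_\lambda$. For $y\ge0$, $\ \mathbb Q_\alpha(\sqrt n|t-\hat t|>y)\le Ce^{L_j-y}$.*

*(b) Under the quantile coupling $(t,t')$ of $\mathbb Q_0$ and $\mathbb Q_1$,*
$$E|t'-t-D_\lambda(v)|\le\varepsilon_{j,n}|D_\lambda(v)|+\delta_n(\Gamma|v|)_\lambda ,$$
*with deterministic $\varepsilon_{j,n}\lesssim L_j^2$. Under (P2), $\varepsilon_{j,n}\to0$ for each fixed $j$.*

*(c) $\|\mathbb Q_0-\mathbb Q_1\|_{TV}\le n\sum_\mu|v_\mu|$.*

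*Proof.* (a) On the stated interval the functions involved are uniformly bounded, so $-l_\alpha''/n\asymp H_{\lambda\lambda}(\theta^*)\asymp1$. By (14) and Lemma 2, $|l_\alpha'(\theta^*_\lambda)|\le n\delta_n\omega_\lambda$, which locates $\hat t$. Since $n^{-1/2}\le\delta_n\omega_\lambda$, the interval $U$ of Lemma 3 lies within $C/\sqrt n$ of $\hat t$. That lemma gives the tail bound.

(b) Put $x=\sqrt n(t-\hat t)$, $D=D_\lambda(v)$ and $\xi=l_1-l_0$. Since $\delta_nL_J\to0$, part (a) gives
$$E_\alpha\big[(1+|x|)^ie^{\delta_n|x|}\big]\lesssim L_j^i,\qquad i\le3 .\tag{16}$$
At any point whose $\lambda$th coordinate is $t$ and whose other coordinates lie on the segment from $\theta_{-\lambda}$ to $\theta'_{-\lambda}$, we have $\|f-f_0\|_\infty\le\delta_n(1+|x|)$. There, (12) gives
$$|H_{\lambda\mu}-A_{\lambda\mu}|\le\delta_n(1+|x|)e^{\delta_n|x|}\Gamma_{\lambda\mu}.\tag{17}$$
The derivative $\xi'(t)$ is the average of $-n\sum_{\mu\ne\lambda}H_{\lambda\mu}v_\mu$ along this segment. Integrating in $t$,
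$$\xi(t)-\xi(\hat t)=\sqrt n\,\{A_{\lambda\lambda}Dx+\mathcal R(x)\},\qquad|\mathcal R(x)|\le\delta_n(1+|x|)^2e^{\delta_n|x|}(\Gamma|v|)_\lambda .\tag{18}$$

Let $g\in C^1(\mathbb R)$ with $|g'|\le1$. The laws $\mathbb Q_\alpha$ form an exponential family with statistic $\xi$. Hence $\alpha\mapsto E_\alpha g(t-\alpha D)$ is continuous on $[0,1]$ and differentiable inside. Write
$$g(t-\alpha D)=g(\hat t-\alpha D)+n^{-1/2}\tilde g(x),$$
so that $\tilde g(0)=0$ and $|\tilde g'|\le1$. By (18),
$$\frac d{d\alpha}E_\alpha g(t-\alpha D)=D\big\{A_{\lambda\lambda}\operatorname{Cov}_\alpha(\tilde g(x),x)-E_\alpha\tilde g'(x)\big\}+\operatorname{Cov}_\alpha(\tilde g(x),\mathcal R(x)).$$
By (16), the last term is at most $C\delta_nL_J^3(\Gamma|v|)_\lambda$ in absolute value, and $\delta_nL_J^3$ is negligible.

Let $\varepsilon_{j,n}$ be the supremum of the absolute value of the braces. It is taken over all $(f_0,w)$ satisfying (3), data in $\Omega_n$, points $\theta,\theta'$, values of $\alpha$, functions $\tilde g$ and indices of level $j$. Then $\varepsilon_{j,n}\lesssim L_j^2$ by (16). Integrate in $\alpha$ and use Kantorovich duality. This bounds the $W_1$-distance between $\mathbb Q_0$ and the translate of $\mathbb Q_1$ by $-D$. The quantile coupling attains that distance, which gives the inequality in (b).

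It remains to show that $\varepsilon_{j,n}\to0$ for fixed $j$. Take any sequence of admissible choices. Along a subsequence, $\lambda$ is fixed and $A_{\lambda\lambda}\to a_0>0$. The points $\hat t$ are bounded. By (17) with $\mu=\lambda$,
$$l_\alpha(\hat t+x/\sqrt n)-l_\alpha(\hat t)\to-a_0x^2/2$$
locally uniformly. By (P2) and the tail bound in (a), the law of $x$ converges to $\mathcal N(0,1/a_0)$ in total variation weighted by $1+x^2$. Under this Gaussian law, $a_0\operatorname{Cov}(\tilde g(x),x)=E\tilde g'(x)$ by Stein's identity. The braces therefore tend to zero, uniformly in $\tilde g$.

(c) For a Borel set $E$,
$$\Big|\frac d{d\alpha}\mathbb Q_\alpha(E)\Big|=|\operatorname{Cov}_\alpha(\mathbf 1_E,\xi)|\le E_\alpha|\xi(t)-\xi(\hat t)|\lesssim\sqrt n\,L_J^2\sum_\mu|v_\mu|,$$
by (16), (18) and $\Gamma_{\lambda\mu}\le1$. Integrate in $\alpha$. ∎

**Lemma 6 (Confinement).** *For every negligible $\eta_n$ there is a negligible $\eta'_n$ with the following property. From any point of $B(\eta_n)$, the Gibbs sampler stays in $B(\eta_n')$ for $\lfloor N\log^2n\rfloor$ steps, except with probability $O(ne^{L_J-m})$.*

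*Proof.* Let $\bar\eta$ be a negligible upper bound for $\eta_n+\|S(\theta^*)\|_{(\infty)}+m\sqrt{N/n}$, and put $\eta'_n=\bar\eta\log^2n$. Call an update *typical* if it lands within $m/\sqrt n$ of the maximiser of the conditional likelihood. By Lemma 5(a), an update from $B(\eta_n')$ is typical except with probability $Ce^{L_J-m}$. It suffices to show by induction that typical updates do not leave $B(\eta'_n)$ during the stated time.

Suppose all earlier states lie in $B(\eta_n')$. Let $\theta=\theta^*+u$ be the new state, obtained by updating $\lambda$. By Lemma 5(a), $\theta$ lies in a possibly larger box whose radius is negligible and determined by $\eta_n'$. Moreover $|S_\lambda(\theta)|\lesssim m/\sqrt n\lesssim\bar\eta\,\omega_\lambda$.

If $|\lambda|>j_1$, then (13) and (14) give
$$|u_\lambda|\le(C\bar\eta+\eta_n'/2)\,\omega_\lambda\le\eta'_n\omega_\lambda .$$

Now suppose $|\lambda|\le j_1$. By Lemma 5(a), each typical update decreases $\ell$ by at most $Cm^2$. A Taylor expansion at $\theta^*$ and (5) give $\ell(\theta^{(0)})\ge\ell(\theta^*)-CnJ\bar\eta^2$. Therefore
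$$\ell(\theta)\ge\ell(\theta^*)-CnJ\bar\eta^2-Cm^2N\log^2n\ge\ell(\theta^*)-Cn\bar\eta^2\log^2n .$$
The same expansion gives
$$\ell(\theta)\le\ell(\theta^*)+Cn\sqrt J\bar\eta\,\|u\|_{(2)}-cn\|u\|_{(2)}^2 .$$
Hence $|u_\lambda|\le\|u\|_{(2)}\lesssim\bar\eta\log n$. This is at most $\eta_n'\omega_\lambda$ for large $n$, because $\omega_\lambda\ge2^{-j_1d/2}$. ∎

**Lemma 7.** *The priors listed in Section 1 satisfy (P1)–(P3) as claimed there.*

*Proof.* The horseshoe density is $h(x)=(2\pi^3)^{-1/2}e^{x^2/2}E_1(x^2/2)$, with $E_1$ the exponential integral [8]. It is symmetric, and continuous and decreasing on $(0,\infty)$. It is equivalent to a multiple of $\log(1/x)$ at $0$ and to a multiple of $x^{-2}$ at infinity. Thus the horseshoe and Student densities satisfy, for some $a>0$ and all $0<x\le y$,
$$h(x)\le C(y/x)^ah(y),\qquad\int_0^xh\le C(1+x)^a\,x\,h(x).$$

*(P1).* Let $\pi$ have density $\sigma^{-1}h(\cdot/\sigma)$ with $\sigma\le1$. Put $u=1/(\sigma\sqrt n)$ and $\phi(x)=u\,h(u(1+\sqrt n|x|))$. Treating $\sqrt n|x|\ge2$ and $\sqrt n|x|<2$ separately, the last display gives
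$$\phi(x)\le\pi(I(x))\le C(1+u)^a\phi(x).$$
It also gives $\phi(y)\le C(1+\sqrt n|x-y|)^a\phi(x)$. So (P1) holds with $C(1+\log(1/\sigma))$ in place of $L_{|\lambda|}$. It holds trivially for a fixed Laplace law and for Lebesgue measure.

For a spike-and-slab law,
$$\tau_n\int_{I(x)}h\le\pi(I(x))\le C\sqrt n\int_{I(x)}h,$$
so the constant is at most $C+\log(\sqrt n/\tau_n)$. In each example these constants are polynomial in $j$, because $\log n\le j^2$ on the levels where $\tau_n$ is used.

*(P2).* For fixed $\lambda$ and large $n$, $\pi_\lambda$ has a density that does not depend on $n$. The claim is immediate wherever this density is continuous and positive. By passing to subsequences, only the horseshoe with $x_n\to0$ remains. In that case
$$\frac{\log|x_n+t/\sqrt n|}{\log(|x_n|+n^{-1/2})}\to1\qquad\text{in }L_{1,\mathrm{loc}}(dt).$$
Indeed, the difference of numerator and denominator is $\log\{|\sqrt nx_n+t|/(\sqrt n|x_n|+1)\}$, which is bounded in $L_{1,\mathrm{loc}}$, while the denominator diverges. The behaviour of $h$ at $0$ then gives (P2).

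*(P3).* For the scaled priors, $\pi_\lambda(|t|>1/n)\lesssim n\sigma$. For the spike-and-slab prior, this probability is at most $\tau_n$. Both bounds are $o(n^{-a})$ for every $a$ when $2^{|\lambda|}\ge n^\epsilon$. ∎
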